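\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=1.25in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem*{claim}{Claim}

\newcommand{\M}{\mathcal M}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\Vh}{V_{\mathrm{hyp}}}
\DeclareMathOperator{\met}{Met}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{Superlevel sets of the Yamabe functional on 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a closed orientable $3$-manifold and let $\la\le 0$. We show that the
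metrics on $X$ with Yamabe constant greater than $\la$ form a space that is empty or
contractible. In particular, if $X$ is hyperbolic and $V$ exceeds its hyperbolic volume,
then the space of metrics with scalar curvature $>-6$ and volume $<V$ is contractible.
This extends the theorem of Bamler and Kleiner on positive scalar curvature, which is the
case $\la=0$, to all negative levels.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $X$ is a closed, connected, orientable $3$-manifold, and $\met(X)$ is its
space of Riemannian metrics with the $C^\infty$-topology. Let $Y(g)$ be the Yamabe
constant of the conformal class of $g$, let $\sigma(X):=\sup Y$, and put
\[ \met_\la(X):=\{g\in\met(X)\;:\;Y(g)>\la\}. \]

Our main result determines the homotopy type of these spaces for $\la\le0$.

\begin{theorem}\label{thm_main}
If $\la\le 0$ and $\la<\sigma(X)$, then $\met_\la(X)$ is contractible.
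\end{theorem}

\noindent
For $\la\ge\sigma(X)$ the space is empty. Let $\Vh(X)$ be the total volume, in curvature
$-1$, of the hyperbolic pieces in the geometric decomposition of the prime factors of $X$.
It follows from Perelman's work that $\sigma(X)=-6\Vh(X)^{2/3}$ if $X$ has an aspherical
prime factor, and that $\sigma(X)>0$ otherwise; see \cite{Per03a}, \cite{And06} and
\cite[\S93]{KL08}. Theorem~\ref{thm_main} therefore has the following consequence.

\begin{corollary}\label{cor_main}
For every $V>\Vh(X)$, the space of metrics on $X$ with scalar curvature $R>-6$ and volume
less than $V$ is contractible.
\end{corollary}

The space $\met_0(X)$ is homotopy equivalent to the space of metrics of positive scalar
curvature. Marques \cite{Mar12} showed that the latter is connected modulo diffeomorphisms
when it is nonempty, and Bamler and Kleiner \cite{BK19} showed that it is then contractible.
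Carlotto and Li \cite{CL24} extended this to manifolds with boundary. Such results fail in
higher dimensions \cite{Hit74,Rub01}. In the opposite direction, Lohkamp \cite{Loh92} proved
that the space of metrics of negative scalar curvature is contractible in every dimension
$\ge3$. None of this describes the metrics with a negative \emph{lower} bound on $Y$, or
equivalently with a negative lower bound on $R$ and an upper bound on the volume. To our
knowledge, even the connectedness of $\met_\la(X)$ was open for $\la<0$.
Theorem~\ref{thm_main} says that no negative level of $Y$ below $\sigma(X)$ can be detected
by a min-max argument over families of metrics.

The proof rests on the method that Bamler and Kleiner developed for diffeomorphism groups
\cite{BK23,BK24}. They pull the singular Ricci flow back to $X$, obtain a continuous family
of partially defined metrics, and fill in the missing parts by induction over the skeleta of
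the parameter space. In their setting the partial metrics are locally homogeneous, the
missing parts are covered by balls, and the obstructions vanish by Hatcher's theorem. We
apply the method at every time of the flow and to all components at once, so the missing
parts need not be balls. We fill them with metrics that are positive for Escobar's
functional \cite{Esc92}. This functional is additive under cutting, so such fillings do not
spoil a negative lower bound on $Y$, whatever their size. The obstructions then vanish by
\cite{BK19,CL24}. The cutting and pasting estimates are in the spirit of
\cite{Kob87,AB02,BH23}.

One of the results we quote calls for comment. We use that a singular Ricci flow is
nonsingular at large times (Theorem~\ref{thm_flow}(5)). Bamler \cite{Bam18} proved this for
Ricci flows with surgery. For singular Ricci flows it is shown in \cite{BK23} when $X$ is
hyperbolic, and it is the finite time extinction theorem \cite{Per03b} when $X$ has no
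aspherical factor. It is stated in \cite[\S2.3]{BK24} that Bamler's proof carries over to
singular Ricci flows on every $X$, but the details are given there only for non-Haken Nil
manifolds. Outside these three classes, Theorem~\ref{thm_main} and Corollary~\ref{cor_main}
depend on that statement, which we do not reprove. It enters only in Lemma~\ref{lem_time}.

We do not treat the levels $\la>0$, where we have no monotonicity under the flow to
work with.

\section{Preliminaries}

This section contains the facts on conformal geometry and singular Ricci flow that go
into the proof of Theorem~\ref{thm_main}.

\subsection{Yamabe constants of domains}

A {\bf domain} is a compact orientable smooth $3$-manifold $A$. It may be closed,
disconnected or empty. Given a metric $g$ on $A$, put
\[
Q_A(\phi):=\int_A\big(8|\nabla\phi|^2+R\phi^2\big)+2\int_{\D A}H\phi^2,
\qquad
y(A,g):=\inf_{\phi\ne0}\frac{Q_A(\phi)}{\|\phi\|_{L^6}^2},
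\]
with $y(\emptyset):=\infty$. Here $H$ is the mean curvature, normalized so that $H=2$ for the
unit ball in $\R^3$. The number $y$ is a conformal invariant \cite{Esc92}, and
$y(X,g)=Y(g)$. We call $(A,g)$ {\bf positive} if $y(A,g)>0$.

The Sobolev and trace inequalities give
$Q_A(\phi)+C\|\phi\|^2_{L^2}\ge c\|\phi\|^2_{H^1}$. Hence $y$ is finite for $A\neq\emptyset$,
it is continuous in the $C^2$-topology, and the following are equivalent:
\begin{itemize}
\item $(A,g)$ is positive.
\item $Q_A(\phi)\ge c\|\phi\|^2_{H^1}$ for some $c>0$ and all $\phi$.
\item The operator $-8\Delta+R$, with the boundary condition $8\D_\nu\phi+2H\phi=0$, has
positive lowest eigenvalue.
\end{itemize}
In particular, a metric with $R>0$ and $H\ge0$ is positive.

Suppose that a closed surface in $\Int A$ cuts $A$ into domains $A_1,A_2$. The boundary terms
along this surface cancel, so $Q_A=Q_{A_1}+Q_{A_2}$. Therefore, if $A_2$ is positive, then
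\begin{equation}\label{eq_add}
y(A)\ge\min\{y(A_1),0\},\quad\text{and $A$ is positive if $A_1$ is.}
\end{equation}

\begin{lemma}\label{lem_balls}
Let $x_1,\dots,x_n$ be distinct interior points of $(A,g)$, and put
$A_\rho:=A\setminus\bigcup_i B(x_i,\rho)$. There is a $c>0$ such that
\[ \liminf_{\rho\to0}y(A_\rho)\ge\min\{y(A),c\}. \]
Moreover, the closed balls $\overline B(x_i,\rho)$ are positive for small $\rho$.
\end{lemma}

\begin{proof}
The last assertion holds because the rescaled balls converge to the Euclidean unit ball.

Every compactly supported function $f$ on $\{|x|\ge\rho\}\subset\R^3$ satisfies
\[
\int|\nabla f|^2\ge\rho^{-1}\int_{|x|=\rho}f^2,
\qquad \int|\nabla f|^2\ge c\|f\|_{L^6}^2,
\]
with $c$ independent of $\rho$. The new boundary spheres of $A_\rho$ have
$H=-(2+o(1))/\rho$. Let $r$ be the distance from $\{x_1,\dots,x_n\}$. If $f$ is supported in
$\{r\le\rho^{1/3}\}$, then $\|f\|_{L^2}=o(1)\|f\|_{L^6}$, and working in normal coordinates
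we get
\[
Q_{A_\rho}(f)\ge(4-o(1))\int|\nabla f|^2-o(1)\|f\|^2_{L^6}\ge c\|f\|^2_{L^6}.
\]
Choose a function $\theta$ of $r$ with $\theta=0$ for $r\le\rho^{2/3}$, $\theta=\pi/2$ for
$r\ge\rho^{1/3}$, and $|\nabla\theta|\le C/(r|\log\rho|)$. Then $\|\nabla\theta\|_{L^3}\to0$.
For $\phi_1:=\phi\cos\theta$ and $\phi_2:=\phi\sin\theta$ we have
\begin{align*}
Q_{A_\rho}(\phi)&=Q_{A_\rho}(\phi_1)+Q_A(\phi_2)-8\int|\nabla\theta|^2\phi^2\\
&\ge c\|\phi_1\|_{L^6}^2+y(A)\|\phi_2\|_{L^6}^2-o(1)\|\phi\|_{L^6}^2 .
\end{align*}
If $y(A)\le0$, use $\|\phi_2\|_{L^6}\le\|\phi\|_{L^6}$. If $y(A)>0$, use
$\|\phi_1\|_{L^6}^2+\|\phi_2\|_{L^6}^2\ge\|\phi\|_{L^6}^2$.
\end{proof}

An {\bf $\eps$-neck} is an embedded copy of $S^2\times[-1,1]$ on which a constant multiple of
the metric has $C^2$-distance less than $\eps$ from the unit cylinder. The central sphere
$\Sigma=S^2\times\{0\}$ has $|H|\le C\eps$ in the rescaled metric. By the trace inequality we
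can fix $\eps$ so small that $R>0$ on the neck and
\[ 2\int_\Sigma|H|\phi^2\le\frac12\int_{A^\pm}\big(8|\nabla\phi|^2+R\phi^2\big) \]
for each half $A^\pm$ of the neck. From now on, a {\bf neck} is an $\eps$-neck for this $\eps$.

Let $A$ be a domain in a Riemannian $3$-manifold whose boundary components are the central
spheres of pairwise disjoint necks. Writing $R=R_+-R_-$, we obtain
$Q_A(\phi)\ge\frac12\int(8|\nabla\phi|^2+R_+\phi^2)-\int R_-\phi^2$. Thus
\begin{equation}\label{eq_neck}
y(A)\ge-\Big(\int_AR_-^{3/2}\Big)^{2/3},\quad\text{and $A$ is positive if $R>0$ on $A$.}
\end{equation}

\subsection{Spaces of metrics}

The obstructions that we meet will vanish because of the next theorem.

\begin{theorem}[\cite{BK19,CL24}]\label{thm_psc}
On a connected domain, the space of metrics with $R>0$ and $H\ge0$ is empty or contractible.
\end{theorem}

Let $Z$ be a domain whose boundary components are spheres. We say that $Z$ has
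{\bf positive type} if it carries a positive metric. This is the case if and only if the closed
manifold $\widehat Z$, obtained by capping off $\D Z$ with balls, has no aspherical prime factor.

Indeed, if there is no such factor, then $\widehat Z$ admits a metric with $R>0$
\cite{Per03a,GL83}, and Lemma~\ref{lem_balls} applies. Conversely, a positive metric is
conformal to one with $R>0$ and $H=0$. The double of $Z$ then admits a metric with $R>0$, so it
has no aspherical factor \cite{GL80,GL83}. Every component of $\widehat Z$ is a connected summand
of a component of this double.

Uniqueness of the prime decomposition now gives:

\begin{lemma}\label{lem_type}
If $Z$ is cut along disjoint spheres in its interior, then $Z$ has positive type if and only if
all the pieces do.
\end{lemma}

Next, we trade a bound on $Y$ for bounds on scalar curvature and volume, in a way that is
continuous in the metric.

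\begin{lemma}\label{lem_conf}
For $g\in\met(X)$ and a smooth function $f>0$, the equation
\[ -8\Delta u+Ru+6u^5=f \]
has a unique positive solution $u=u[g,f]$. It is continuous in $(g,f)$ and nondecreasing in $f$,
and $u^4g$ has $R>-6$. If $\la<0$ and $g$ ranges over a compact subset of $\met_\la(X)$, then
for all small constants $\delta>0$ we have
\[ 6\vol\big(u[g,\delta]^4g\big)^{2/3}<-\la. \]
\end{lemma}

\begin{proof}
Small constants are subsolutions and large constants are supersolutions, so a solution exists.
Let $u,u'$ be solutions for $f\le f'$, and suppose that $\theta:=\max u/u'>1$. At a maximum point
we get $f-\theta f'\ge6(\theta^5-\theta)(u')^5>0$, which is impossible. This proves monotonicity
and uniqueness. The linearization $-8\Delta+R+30u^4$ sends $u$ to a positive function, so it is
invertible, and continuity follows. The scalar curvature of $u^4g$ is $-6+fu^{-5}$.

Finally let $f=\delta$ and $V:=\int u^6$. Multiplying the equation by $u$ and integrating gives
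\[ Y(g)V^{1/3}+6V\le\delta\vol(g)^{5/6}V^{1/6}. \]
On the compact set we have $Y\ge\la_1$ for some $\la_1>\la$. If $6V^{2/3}\ge-\la$, it follows that
$\la_1-\la\le C\delta$, with $C$ independent of $g$. This fails for small $\delta$.
\end{proof}

\subsection{Singular Ricci flows}

Every metric on $X$ is the initial condition of a singular Ricci flow $\M$, which is unique up to
isometry \cite{KL17,BK22}. It is a $4$-manifold with a time function $t$, a time vector field $\D_t$,
and metrics on the time-slices $\M_t$ that evolve by Ricci flow along $\D_t$. We identify $\M_0$ with
$X$. A point is {\bf bad} if its $\D_t$-trajectory does not extend back to time $0$.

Let $(g_p)_{p\in P}$ be a continuous family in $\met(X)$, where $P$ is a compact metric space, and let
$\M^p$ be the flow starting from $g_p$.

\begin{theorem}[Properties of singular Ricci flows]\label{thm_flow}
\leavevmode
\begin{enumerate}[label=(\arabic*)]
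\item For all $T$ and $\Lambda$, the subset $\{t\le T,\ R\le\Lambda\}$ of $\M^p$ is compact.
\item A component of a time-slice has finitely many ends. Arbitrarily far out in each end there is
a neck whose central sphere cuts off that end.
\item A component of a time-slice contains only finitely many bad points.
\item Fix $p_0$, $T$, $\Lambda$ and a compact set $C\subset\M^{p_0}_{\le T}$. Then $C$ has a neighborhood
$U$ in $\M^{p_0}_{\le T}$ with the following property. For $p$ near $p_0$ there are time-preserving open
embeddings $\psi_p:U\to\M^p_{\le T}$, equal to the identity of $X$ at time $0$, such that $R>\Lambda$ on
$\M^p_{\le T}\setminus\psi_p(U)$. As $p\to p_0$, the pullbacks under $\psi_p$ of the metric and of $\D_t$
converge smoothly to those of $\M^{p_0}$.
\item For large $T$, depending on $p$, the restriction $\M^p_{\ge T}$ is an ordinary Ricci flow on a closed,
possibly empty manifold $M$ with $\Vh(M)\le\Vh(X)$.
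\end{enumerate}
\end{theorem}

Assertions (1)--(3) are from \cite{KL17}; for (2) see also \cite[Theorem~2.16]{BK23}, and for (3) see
\cite[Theorem~7.1]{KL17}. Assertion (4) is the stability theorem \cite[Theorem~1.5]{BK22}, in the smooth
form given in \cite[\S4]{BK19}. The sources for (5) were described in the introduction. The inequality in
(5) holds because the prime factors of $M$ other than $S^3$ are among those of $X$
\cite[Theorem~2.16]{BK23}.

Assume now that every $g_p$ has $R\ge-6$. By (1) the maximum principle applies to $R$, and it gives
$R\ge-6/(1+4t)$. By (3) almost every point of a time-slice is not bad. Hence
\[ v(p,t):=(1+4t)^{-3/2}\vol(\M^p_t) \]
is nonincreasing in $t$, and
\begin{equation}\label{eq_Rminus}
\Big(\int_{\M^p_t}R_-^{3/2}\Big)^{2/3}\le6\,v(p,t)^{2/3}.
\end{equation}

\begin{lemma}\label{lem_time}
For every $V>\Vh(X)$ there is a $T>0$ such that $v(p,T)<V$ for all $p\in P$.
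\end{lemma}

\begin{proof}
We first consider a single flow.

\begin{claim}
$\lim_{t\to\infty}v(p,t)\le\Vh(X)$ for every $p$.
\end{claim}

\begin{proof}
By Theorem~\ref{thm_flow}(5) we may consider an ordinary immortal flow $g(t)$ on a closed manifold $M$,
and we may argue on each component separately. Put $\hat g:=(1+4t)^{-1}g$ and
$\tau:=\frac14\log(1+4t)$. The metrics $\hat g$ have uniformly bounded curvature
\cite[Corollary~1.2]{Bam18}. With respect to $\hat g$, let $s:=R+6\ge0$ and $E:=\Ric+2\hat g$. Then
\[
\frac d{d\tau}\vol(\hat g)=-\int s,\qquad
\frac d{d\tau}\int s=\int\big(2|E|^2-4s-s^2\big).
\]
Since $s$ and the volume are bounded, first $\int s$ and then $\int|E|^2$ is integrable in $\tau$. So
$\int|E|\to0$ along a sequence of times tending to infinity. As $v$ is monotone, it is enough to consider
these times.

Fix a small $\mu>0$. By \cite[Theorem~1.4]{Bam18}, at large times there are metrics $g'$, which are
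$\mu$-close to $\hat g$ in $C^2$, such that one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item $\hat g$ converges to a hyperbolic metric, or its diameter tends to $0$.
\item A finite cover of $M$ fibers over $S^1$, and the fibers are the orbits of local $g'$-isometric
$T^2$-actions.
\item $M$ is divided along tori into pieces of three kinds. The first are truncations of the hyperbolic
pieces of $M$. Their total volume tends to $\Vh(M)$, and their boundary tori lie further and further out in
the cusps. The second are Seifert pieces of bounded number and diameter, on which the injectivity radius
tends to $0$. The third are, up to a double cover, copies of $T^2\times I$ on which $g'$ is $T^2$-invariant.
Each of their boundary tori adjoins a piece of the first or second kind.
\end{enumerate}
Case (i) is clear. Where $g'$ is $T^2$-invariant, let $r$ be arclength on the orbit space and let $a(r)$ be the
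area of the orbit $T_r$. For small $\mu$ we have
\[
a''=-\big(R_{g'}-\Ric_{g'}(\D_r,\D_r)\big)a\ge\int_{T_r}(3-2|E|).
\]
So every compactly supported function $\chi(r)$ with values in $[0,1]$ satisfies
\begin{equation}\label{eq_cusp}
3\int\chi\,dV_{g'}\le\int\chi''\,dV_{g'}+2\int|E|\,dV_{g'} .
\end{equation}
In case (ii), take $\chi=1$. This shows that the volume tends to $0$.

In case (iii), let $S$ be the union of the Seifert pieces and the boundary tori of the hyperbolic pieces.
The $2$-neighborhood of $S$ is covered by boundedly many balls of bounded radius, at whose centers the
injectivity radius tends to $0$. The curvature is bounded, so the volume of this neighborhood tends to $0$.
On each piece of the third kind, apply \eqref{eq_cusp} with $\chi=1$ at distance $\ge1$ from the boundary and
$|\chi''|\le C$. It follows that the total volume of these pieces tends to $0$ as well.
\end{proof}

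Given $p_0$, choose $T_0$ such that $\M^{p_0}_{\ge T_0}$ is nonsingular and $v(p_0,T_0)<V$. Apply
Theorem~\ref{thm_flow}(4) with $\Lambda=2$ to the compact set $C:=\M^{p_0}_{[T_0,T_0+1]}$. For $p$ near $p_0$, the
set $\psi_p(C)$ is open and closed in $\M^p_{[T_0,T_0+1]}$, and $R>2$ on its complement. Since
$\D_tR\ge\Delta R+\frac23R^2$, the maximum principle shows that this complement is empty at time $T_0+1$. Thus
$v(p,T_0+1)<V$ for all $p$ near $p_0$. The lemma follows from the compactness of $P$ and the monotonicity of $v$.
\end{proof}

\section{Proof of Theorem~\ref{thm_main}}

The case $\la=0$ is \cite{BK19}, so we fix $\la<0$ with $\la<\sigma(X)$. By the formula for $\sigma(X)$ in the
introduction,
\begin{equation}\label{eq_level}
6\Vh(X)^{2/3}<-\la .
\end{equation}

Let $(g_p)_{p\in P}$ be a compact family with $R\ge-6$. For $q=(p,t)$ write $\M_q:=\M^p_t$. Let $W_q\subset X$ be the
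open set of points whose trajectories survive until time $t$. The flow of $\D_t$ gives an open embedding
$\Phi_q:W_q\to\M_q$, whose image omits exactly the bad points. Let $g_q$ be the pullback of the metric of $\M_q$. As
in \cite{BK23,BK24}, the pairs $(W_q,g_q)$ form a continuous family of partially defined metrics on $X$. That is, by
Theorem~\ref{thm_flow}(4) a compact subset of $W_{q_0}$ lies in $W_q$ for $q$ near $q_0$, and on it $g_q$ depends
continuously on $q$.

We now single out the parts of these metrics that will be kept. A {\bf truncation} of $\M_q$ is a domain
$N\subset\M_q$ whose boundary components are the central spheres of pairwise disjoint necks, such that $R>0$ on
$\M_q\setminus\Int N$. A {\bf core} at $q$ is a domain $K\subset W_q$, possibly empty, such that:
\begin{itemize}
\item $\Phi_q(K)=N\setminus\bigcup_i\Int B_i$, where $N$ is a truncation and the $B_i\subset\Int N$ are finitely many
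disjoint, closed, positive $3$-balls.
\item $y(K,g_q)>\la$.
\end{itemize}
The boundary of a core consists of spheres.

\begin{lemma}\label{lem_core}
\leavevmode
\begin{enumerate}[label=(\arabic*)]
\item A core at $q_0$ is a core at every $q$ near $q_0$.
\item Suppose that $6v(q)^{2/3}<-\la$, and let $K_1,\dots,K_n$ be cores at $q$, where $n\ge0$. Then there is a core
$K$ at $q$ such that, for all $j$, we have $K_j\subset\Int K$ and $(K\setminus\Int K_j,g_q)$ is positive.
\item If $K$ is a core at $(p,0)$, then $(X\setminus\Int K,g_p)$ is positive.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $N$ and $B_i$ be as in the definition. Combine Theorem~\ref{thm_flow}(4) with the flow of $\D_t$ for a short
time. For $q$ near $q_0$ we obtain embeddings $\iota_q$, from a neighborhood of $N$ and its necks into $\M_q$, whose
pullback metrics converge smoothly to the metric of $\M_{q_0}$. Moreover $\iota_q^{-1}\circ\Phi_q\to\Phi_{q_0}$
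smoothly near $K$. After composing $\iota_q$ with diffeomorphisms that converge to the identity, we may assume that
$\iota_q\circ\Phi_{q_0}=\Phi_q$ on $K$.

Suppose that $q_i\to q_0$ and that $x_i\in\M_{q_i}$ are points with $R\le0$. By Theorem~\ref{thm_flow}(1) and (4), they
subconverge to a point of $\M_{q_0}$ with $R\le0$, and this point lies in $\Int N$. So $R>0$ outside $\iota_q(\Int N)$
for $q$ near $q_0$. All other conditions in the definition are open in the $C^2$-topology. Hence $\iota_q(N)$ and
$\iota_q(B_i)$ exhibit $K$ as a core at $q$.

(2) Let $N_j$ be the truncation belonging to $K_j$. The union $C$ of $\{R\le0\}$, the $N_j$ and their necks is compact,
so it meets only finitely many components of $\M_q$. Use Theorem~\ref{thm_flow}(2) to cut off all ends of these
components along disjoint necks that avoid $C$ and the finitely many bad points in these components. This gives a
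truncation $N$ with $C\subset\Int N$. By \eqref{eq_neck} and \eqref{eq_Rminus}, we have $y(N)>\la$.

The domain $A_j:=N\setminus\Int\Phi_q(K_j)$ is the disjoint union of $N\setminus\Int N_j$ and the balls belonging to
$K_j$. It is positive by \eqref{eq_neck}. Every bad point of $N$ lies in $\Int A_j$. Remove from $N$ the open
$\rho$-balls around its bad points, and let $K$ be the preimage of the result under $\Phi_q$. Apply
Lemma~\ref{lem_balls} to $N$ and to each $A_j$. For small $\rho$, it shows that $K$ has the required properties.

(3) The domain $X\setminus\Int K$ is the disjoint union of $X\setminus\Int N$ and the balls $B_i$, so it is positive by
\eqref{eq_neck}.
\end{proof}

The next lemma plays the role that the extension of homogeneous metrics over a ball plays in \cite{BK23,BK24}. It makes
no assumption on the geometry of the boundary spheres.

\begin{lemma}[Extending metrics over the complement of a core]\label{lem_extend}
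Let $K\subset X$ be a domain bounded by spheres, and assume that $Z:=X\setminus\Int K$ has positive type. Suppose that
$m\ge0$ and:
\begin{enumerate}[label=(\roman*)]
\item $(g_q)_{q\in D^m}$ is a continuous family of metrics on a neighborhood of $K$.
\item $(G_q)_{q\in\D D^m}$ is a continuous family of metrics on $X$, such that $G_q=g_q$ on a fixed neighborhood of $K$
and $(Z,G_q)$ is positive.
\end{enumerate}
Then $G$ extends to a continuous family over $D^m$, such that for all $q$:
\begin{enumerate}[label=(\alph*)]
\item $G_q=g_q$ on $K$.
\item $(Z,G_q)$ is positive.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Sigma:=\D Z$. Fix a collar $\Sigma\times[0,1]$ in $Z$ with coordinate $r$, and a cutoff function
$\chi:[0,\infty)\to[0,1]$ that equals $1$ near $0$ and vanishes for $r\ge\frac12$.

\emph{Step 1: Extension without boundary conditions.}
For $q\in\D D^m$, let $\phi_q>0$ be the $L^2$-normalized lowest eigenfunction of $-8\Delta+R$ on each component of
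$(Z,G_q)$, with the boundary condition $8\D_\nu\phi+2H\phi=0$. It depends continuously on $q$. The metrics
$(1-s+s\phi_q)^4G_q$, $s\in[0,1]$, are positive, and for $s=1$ they satisfy $R>0$ and $H=0$. By Theorem~\ref{thm_psc},
there is therefore a continuous family $(h_q)_{q\in D^m}$ of positive metrics on $Z$ with $h_q=G_q$ for $q\in\D D^m$. For
$m=0$ this is the assumption that $Z$ has positive type.

We will modify $h_q$ three times. Each modification is continuous in $q$ and is trivial for $q\in\D D^m$.

\emph{Step 2: Matching the induced metrics on $\Sigma$.}
Orient each component of $\Sigma$ and mark three points on it. For a metric $\gamma$ on this component, let $f[\gamma]$ be
the orientation preserving conformal diffeomorphism onto $\mathbb C\cup\{\infty\}$ that sends the marked points to
$0,1,\infty$. It depends smoothly on $\gamma$; see \cite{ES70}. Let $\gamma_q$ and $\gamma'_q$ be the metrics induced by
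$g_q$ and $h_q$, and put
\[ f_{q,s}:=f[\gamma_q']^{-1}\circ f[(1-s)\gamma'_q+s\gamma_q]. \]
Then $f_{q,0}$ is the identity and $f_{q,1}^*\gamma'_q=e^{2w_q}\gamma_q$ for a function $w_q$ on $\Sigma$. Pull $h_q$ back by the
diffeomorphism $(x,r)\mapsto(f_{q,\chi(r)}(x),r)$ and multiply it by $e^{-2\chi(r)w_q}$. This preserves positivity, and
afterwards $h_q$ induces $\gamma_q$.

\emph{Step 3: Matching the normals.}
Let $L_q$ be the automorphism of $TZ|_\Sigma$ that fixes $T\Sigma$ and sends the inward unit normal of $g_q$ to that of $h_q$.
The maps $L_{q,s}:=(1-s)\operatorname{id}+sL_q$ are invertible for $s\in[0,1]$. The endomorphism
$(\D_sL_{q,s})L_{q,s}^{-1}$ vanishes on $T\Sigma$, so it equals $\xi_{q,s}\otimes dr$ for a vector field $\xi_{q,s}$ along $\Sigma$.
Extend $\xi_{q,s}$ to the collar, independently of $r$. The time-one map of the time-dependent vector field
$r\chi(r)\xi_{q,s}$ fixes $\Sigma$ and has differential $L_q$ along $\Sigma$. After pulling $h_q$ back by this map, we have
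$h_q=g_q$ as tensors at every point of $\Sigma$.

\emph{Step 4: Matching the germs.}
For small $\delta>0$ put $k:=\chi(r/\delta)(g_q-h_q)$. Define $G_q:=h_q+k$ on $Z$ and $G_q:=g_q$ on $K$. This is a smooth metric on
$X$, and by (ii) it is the given metric when $q\in\D D^m$. It remains to check (b).

The tensor $k$ vanishes along $\Sigma$ and is supported in $\{r\le\delta\}$. Uniformly in $q$, we have
\[ |k|\le C\delta,\qquad|\nabla k|\le C,\qquad|\nabla^2k|\le C/\delta. \]
So the curvature of $h_q+sk$ is at most $C/\delta$ for $s\in[0,1]$. Along this path
\[
\D_sR=\Div\Div k-\Delta\tr k-\langle\Ric,k\rangle,\qquad
2\D_sH=\D_\nu\tr k-(\Div k)(\nu),
\]
where the second formula uses $k|_\Sigma=0$. Integrate the first two terms of $\D_sR$ against $\phi^2$ by parts once. The resulting
boundary term cancels the variation of $2\int_\Sigma H\phi^2$. The terms in which curvature multiplies $k$ have bounded
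coefficients. Hence
\[
|\D_sQ_Z(\phi)|\le C\delta\int_Z|\nabla\phi|^2+C\int_{\{r\le\delta\}}\big(\phi^2+|\phi|\,|\nabla\phi|\big)
\le C\delta^{1/3}\|\phi\|^2_{H^1},
\]
because $\|\phi\|_{L^2(r\le\delta)}\le C\delta^{1/3}\|\phi\|_{L^6}$. For the metrics $h_q$ we have $Q_Z(\phi)\ge c\|\phi\|^2_{H^1}$,
with $c>0$ independent of $q\in D^m$. So (b) holds for small $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
The space $\met_\la(X)$ is a nonempty open subset of a Fr\'echet space. By \cite{Pal66} it suffices to show that every continuous
family $(g_p)_{p\in S^k}$ in $\met_\la(X)$, $k\ge0$, is null-homotopic.

Since $\met(X)$ is convex, the family extends over $D^{k+1}$, as a family in $\met(X)$. Replace $g_p$ by $u[g_p,\delta]^4g_p$, with
$\delta$ small. On $S^k$ this is a homotopy within $\met_\la(X)$, as $Y$ is a conformal invariant. By Lemma~\ref{lem_conf} we now have
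$R>-6$ for all $p\in D^{k+1}$, and $6v(p,0)^{2/3}<-\la$ for $p\in S^k$. By \eqref{eq_level} and Lemma~\ref{lem_time}, there is a $T>0$
with $6v(p,T)^{2/3}<-\la$ for all $p\in D^{k+1}$. The set
\[ \Omega:=\big(S^k\times[0,T]\big)\cup\big(D^{k+1}\times\{T\}\big) \]
is a $(k+1)$-ball with boundary $S^k\times\{0\}$. As $v$ is monotone in time,
\[ 6v(q)^{2/3}<-\la\qquad\text{for all }q\in\Omega. \]
So Lemma~\ref{lem_core}(2) applies at every point of $\Omega$. We will construct a continuous map $G:\Omega\to\met_\la(X)$ with
$G_{(p,0)}=g_p$, and this will prove the theorem.

\begin{claim}
If $K$ is a core at a point of $\Omega$, then $X\setminus\Int K$ has positive type.
\end{claim}

\begin{proof}
Suppose that $K\subset\Int K'$ are cores at $q$ and that $K'\setminus\Int K$ is positive. By Lemma~\ref{lem_type}, the domain
$X\setminus\Int K$ has positive type if and only if $X\setminus\Int K'$ does. By Lemma~\ref{lem_core}(2), the assertion therefore holds
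either for all cores at $q$ or for none. By Lemma~\ref{lem_core}(1), this alternative is locally constant in $q$. The assertion holds on
$\D\Omega$ by Lemma~\ref{lem_core}(3), and $\Omega$ is connected.
\end{proof}

\emph{Choice of cores.}
A {\bf patch} is a pair $(U,K)$, where $U\subset\Omega$ is open and $K$ is a core at every point of $\overline U$. For
$j=k+1,k,\dots,0$, in this order, we choose a finite set of patches of {\bf level $j$} whose open sets cover $\Omega$. We require that,
whenever $(U,K)$ has lower level than $(U',K')$ and $U\cap U'\ne\emptyset$,
\begin{equation}\label{eq_nested}
K'\subset\Int K,\quad\text{and $(K\setminus\Int K',g_q)$ is positive for all $q\in U$.}
\end{equation}
Suppose that the levels above $j$ have been chosen, and let $q_0\in\Omega$. Apply Lemma~\ref{lem_core}(2) at $q_0$ to the cores of those
earlier patches $(U',K')$ for which $q_0\in\overline{U'}$, and let $K$ be the resulting core. Choose a neighborhood $U$ of $q_0$ that misses
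the open sets of all other earlier patches. If $U$ is small, then $(U,K)$ is a patch by Lemma~\ref{lem_core}(1), and \eqref{eq_nested} holds
because positivity is an open condition. A finite subcover gives the patches of level $j$.

Triangulate $\Omega$ so finely that, for each level, every simplex lies in the open set of some patch of that level. To each $j$-simplex
$\alpha$ assign a patch $(U_\alpha,K_\alpha)$ of level $j$ with $\alpha\subset U_\alpha$, and put $Z_\alpha:=X\setminus\Int K_\alpha$.

\emph{Induction over the skeleta.}
We construct $G$ so that for every simplex $\alpha$ and every $q\in\alpha$,
\begin{equation}\label{eq_ind}
G_q=g_q\ \text{on }K_\alpha,\quad\text{and $(Z_\alpha,G_q)$ is positive.}
\end{equation}
On $\D\Omega$ put $G_{(p,0)}:=g_p$. Then \eqref{eq_ind} holds for the simplices of $\D\Omega$, by Lemma~\ref{lem_core}(3).

Let $\alpha$ be any other simplex, and assume that $G$ is defined on its proper faces. Let $q$ lie in a proper face $\beta$. By
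\eqref{eq_nested}, $K_\beta$ is a neighborhood of $K_\alpha$, and $G_q=g_q$ on $K_\beta$. Moreover
\[ Z_\alpha=Z_\beta\cup(K_\beta\setminus\Int K_\alpha), \]
and both parts are positive for $G_q$, by \eqref{eq_ind} and \eqref{eq_nested}. Hence $(Z_\alpha,G_q)$ is positive by \eqref{eq_add}. In view of
the Claim, Lemma~\ref{lem_extend} now extends $G$ over $\alpha$ so that \eqref{eq_ind} holds. This completes the induction.

Finally, for $q\in\alpha$, we conclude from \eqref{eq_add}, \eqref{eq_ind} and the definition of a core that
\[ Y(G_q)\ge\min\{y(K_\alpha,g_q),0\}>\la. \qedhere \]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_main}]
Let $\mathcal S$ be the space in question, and put $\la:=-6V^{2/3}$. Then $\la<0$ and $\la<\sigma(X)$. If $R>-6$, then H\"older's inequality gives
$Y(g)\ge-6\vol(g)^{2/3}$. So $\mathcal S$ is an open subset of $\met_\la(X)$, and it is nonempty by Lemma~\ref{lem_conf}.

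By Theorem~\ref{thm_main}, a family $(g_p)_{p\in S^k}$ in $\mathcal S$ extends to a family in $\met_\la(X)$ over $D^{k+1}$. For small $\delta$, the
metrics $u[g_p,\delta]^4g_p$, $p\in D^{k+1}$, lie in $\mathcal S$. We may also assume that $\delta<R_{g_p}+6$ for all $p\in S^k$. For these $p$ put
\[ f_s:=(1-s)(R_{g_p}+6)+s\delta,\qquad s\in[0,1]. \]
We have $u[g_p,f_0]=1$, and $u[g_p,f_s]\le1$ by monotonicity. So the metrics $u[g_p,f_s]^4g_p$ lie in $\mathcal S$, and they form a homotopy from the given
family to one that extends over $D^{k+1}$ in $\mathcal S$. Thus $\mathcal S$ is weakly contractible, and hence contractible \cite{Pal66}.
\end{proof}

\end{document}
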